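\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{tm}{Theorem}[subsection]
\newtheorem{pr}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\newtheorem{co}[tm]{Corollary}
\newcommand{\C}{\mathbf C}
\newcommand{\oh}{\mathcal O}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\R}{\mathcal R}
\newcommand{\N}{\mathcal N}
\newcommand{\g}{\mathfrak g}
\newcommand{\bo}{\mathfrak b}
\newcommand{\nil}{\mathfrak n}
\newcommand{\h}{\mathfrak h}
\newcommand{\Com}{\mathrm{Com}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[The universal moduli space over planar curves]
{The Universal Moduli Space of Semistable Sheaves over Curves with Planar Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

\subsection{Degenerations of the Moduli Problem of Pairs}
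Fix $g\geq2$, a rank $r$, and a degree $e$. The ground field is the field $\C$ of complex numbers. In [P], Pandharipande compactifies the moduli space of pairs $(C,E)$, where $E$ is a semistable bundle on a nonsingular curve $C$ of genus $g$. His projective variety $\overline{U_g(e,r)}$ parametrizes semistable torsion free sheaves on stable curves. It maps to $\overline{M_g}$, and the original pairs are dense in it. Density is proven from the classification of torsion free modules at a node.

Curves with worse singularities occur in other compactifications of $M_g$ and in linear systems on surfaces. In rank $1$, the natural class is that of curves with planar singularities. Over such curves, compactified Jacobians form flat families with Cohen--Macaulay fibers. In higher rank, the torsion free modules at a general planar singularity admit no usable classification. Here all planar singularities and all ranks are treated at once.

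\subsection{Results}
A {\em planar curve} is a connected, reduced, projective curve of embedding dimension at most $2$ at every point. Let $\B$ be the stack of planar curves of arithmetic genus $g$ with ample canonical bundle. It contains the stack of stable curves as a dense open substack. Let $\T\to\B$ be the stack of pairs $(C,E)$ with $E$ torsion free of uniform rank $r$ and degree $e$. Let
$$\eta:\U\to\B$$
be the relative moduli space of semistable pairs. The morphism $\eta$ is representable and locally projective. The coarse space of the part of $\U$ over the stable curves is $\overline{U_g(e,r)}$.

\begin{tm}\label{one}
The stack $\U$ is irreducible, and the pairs with $C$ nonsingular are dense in it. Every fiber of $\eta$ has pure dimension $r^2(g-1)+1$. The classes of vector bundles are dense in every fiber.
\end{tm}

The planar hypothesis cannot be removed. Already for $r=1$, the last assertion fails for every integral curve which is not planar ([R1], [KK]).

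Theorem \ref{one} is deduced from a flatness statement, which is the main result. Let $j:\T^0\hookrightarrow\T$ be the locus of vector bundles, and let $\lambda$ denote the determinant of cohomology. Define the {\em theta sheaf} by
$$\vartheta=j_*\,\lambda(\det E)^{-1}.$$

\begin{tm}\label{two}
The sheaf $\vartheta$ is coherent and flat over $\B$. Its restriction to every fiber of $\T\to\B$ is Cohen--Macaulay and is supported on the whole fiber.
\end{tm}

In particular, the Verlinde numbers $\chi(\Theta^k\otimes\det^*\theta)$ of a nonsingular curve are Euler characteristics on the moduli space of every planar curve (Corollary \ref{verl}).

In [P], the parameter space is shown to be nonsingular when $r=1$. The following holds in every rank.

\begin{tm}\label{three}
There is a projective birational morphism $\widetilde\T\to\T$ with the following properties.
\begin{enumerate}
\item[(i.)] $\widetilde\T$ is normal and Gorenstein.
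\item[(ii.)] The morphism is an isomorphism outside codimension $2$ in both stacks, and the canonical bundle of $\widetilde\T$ is relatively ample.
\item[(iii.)] $\det E$ extends over $\widetilde\T$ to a flat family of rank $1$ torsion free sheaves.
\end{enumerate}
\end{tm}

The strongest statement one could ask for is that $\T\to\B$ is itself flat with reduced fibers. This is neither proven nor disproven here. Theorem \ref{two} gives flatness for the rank $1$ sheaf $\vartheta$, and $\vartheta$ need not be invertible. Two results bearing on the question are established in section \ref{sing}. For large rank and multiplicity, the normalization of $\T$ does not have rational singularities. On the other hand, at a point $p$ of multiplicity $m$, the fiber is reduced to order $m$ at the sheaves of type $\mathfrak m_p^{\oplus r}$.

\subsection{The Method}
The stack $\T$ is locally modelled on the scheme of triples $(A,B,f)$, where $A,B$ are matrices, $f$ is a polynomial in two variables, and
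$$[A,B]=0,\qquad f(A,B)=0.$$
The two equations are studied in turn. In section \ref{kos}, a trace map exhibits the Koszul homology of the first equation as a direct summand of a Cohen--Macaulay module studied by Ginzburg. In section \ref{loc}, the second equation is regarded as a $1$-cycle of the Koszul complex. Multiplication by this cycle yields a resolution of $\vartheta$. Theorems \ref{one} and \ref{two} follow in section \ref{glob}. Theorem \ref{three} also requires Haiman's results on the Hilbert scheme of points, and is proven in section \ref{gor}.

\subsection{Relationship with Past Results}
The existence of $\U$ is due to Simpson [Si]. The density of vector bundles on a fixed integral planar curve is due to Altman, Iarrobino and Kleiman [AIK] and to Rego [R1], [R2]. A different proof is given here. The rank $1$ theory for reducible planar curves is in [MRV]. Grimes [Gr] extends the construction of [P] to several spaces of the Hassett--Keel program, with a complete description for pseudo-stable curves. For nodal curves, the local structure of $\T$ is known in all ranks from Faltings [F] and Sun [Su], and Schmitt [Sc] constructs a compactification by vector bundles on semistable curves. Theorems \ref{two} and \ref{three} appear to be new for $r\geq2$ and general planar singularities.

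Several ideas are borrowed. The use of an isospectral variety to extend a line bundle to a Cohen--Macaulay sheaf is modelled on Arinkin's Poincar\'e sheaf [Ar]. The periodic complex of section \ref{loc} is the spinor complex of an isotropic section, as in [PV] and [OT]. The dimension argument of section \ref{gor} follows [BKR].

Proposition \ref{split} implies that the scheme of commuting matrices is reduced and Cohen--Macaulay, as conjectured by Artin and Hochster. Ginzburg [Gi] proved that the normalization is Cohen--Macaulay, and Gan and Ginzburg [GG] proved that the ring of invariants is reduced. A proof of the conjecture by other methods has been announced by Charbonnel [Ch]. It is not used here, and no priority is claimed for this consequence.

\section{The Moduli Problem}

\subsection{Definitions}
Planar curves are unobstructed and smoothable. Hence $\B$ is nonsingular, and the nonsingular curves are dense in it.

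Let $\omega_i$ be the degree of $\omega_C$ on the component $C_i$. A torsion free sheaf $E$ has {\em uniform rank} $r$ if it has rank $r$ on each $C_i$. Its degree is $\chi(E)-r(1-g)$. It is {\em semistable} if
$$\frac{\chi(F)}{\sum s_i\omega_i}\leq\frac{\chi(E)}{r(2g-2)}$$
for every nonzero subsheaf $F$ of multirank $(s_i)$. A flat family of torsion free sheaves is locally free along the nonsingular points of the fibers. These points are dense in each fiber, so uniform rank is an open and closed condition.

Let $S\to\B$ be a morphism from a scheme of finite type. By [Si, Theorem 1.21], the semistable part of $\T_S$ is the quotient stack of an open subscheme of a Quot scheme by a general linear group. The good quotient $\U_S$ exists, is projective over $S$, and commutes with base change. The schemes $\U_S$ define $\U$.

\subsection{Local Models}\label{models}
Let $G=GL_n$ and $\g=\mathfrak{gl}_n$. Let $\Com\subset\g\times\g$ be the subscheme defined by the entries of $[A,B]$. A point of $\Com$ is a $\C[x,y]$-module $M$ of length $n$ with a basis. Let $P$ be the variety of nonzero polynomials $f(x,y)$ of degree at most $d$. Define
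$$Z=\{(A,B,f):f(A,B)=0\}\subset\Com\times P.$$
The fiber $Z_f$ parametrizes modules on the curve $f=0$. Let $\Hilb$ be the Hilbert scheme of $n$ points in $\C^2$. Its tautological bundle $V$ has fiber $\C[x,y]/I$ at the ideal $I$.

For a morphism $S\to P$, $s\mapsto f_s$, write $Z_S=Z\times_PS$ and
$$\Hilb_S=\{(I,s):f_s\in I\}\subset\Hilb\times S.$$

\begin{lm}\label{chart}
Let $(C,E)\in\T$. There exist integers $n,d$, a smooth morphism $S\to\B$ with family $\mathcal C$, a morphism $S\to P$, and smooth $S$-morphisms
$$\T_S\longleftarrow Q\longrightarrow Z_S$$
with the following properties.
\begin{enumerate}
\item[(i.)] A point $q\in Q$ maps to $(C,E)$.
\item[(ii.)] Over $Q$, there is an exact sequence $0\to E\to W^{\oplus r}\to M\to0$, where $W$ is a line bundle on $\mathcal C$. Near the support of $M$, the bundle $W$ is trivial and $\mathcal C_s$ is the curve $f_s=0$.
\item[(iii.)] $\Hilb_S\to\Hilb$ is smooth at the subschemes of $C$ supported in the support of $M_q$.
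\end{enumerate}
\end{lm}

\begin{proof}
Let $W$ be a power of $\omega_C$ for which $E^*\otimes W$ is globally generated and has no $H^1$. Then $r$ general sections give an injection $E\to W^{\oplus r}$. The cokernel $M$ has finite length $n$. Let $\Sigma$ be its support.

Choose $b$ so that $\omega_C^b$ is very ample and $H^1(\omega_C^b\otimes I_\zeta)=0$ for all subschemes $\zeta$ of length at most $n$. Since $C$ is planar, three general sections of $\omega_C^b$ give a finite map $\iota:C\to\mathbf P^2$ which is a closed embedding over a neighborhood of $\iota(\Sigma)\subset\C^2$. Let $S$ be a small smooth chart, at this point, of the stack of curves with three sections of $\omega^b$. Let $f_s$ be an equation of the Fitting support of $\iota_*\oh_{\mathcal C_s}$. By Nakayama's Lemma, $\iota$ identifies $\mathcal C$ with $\{f_s=0\}$ near $\Sigma$.

Let $Q$ parametrize length $n$ quotients $W^{\oplus r}\to M$ near the given one, together with a basis of $H^0(M)$. Then $Q$ is open in the vector bundle $\mathrm{Hom}(W^{\oplus r},M)$ over an open set of $Z_S$. Since $C$ is Gorenstein, $\mathrm{Ext}^1(E,W)=H^1(E^*\otimes W)=0$. Hence $\mathrm{Hom}(E,W^{\oplus r})$ is a vector bundle near $(C,E)\in\T_S$, and $Q$ is a $G$-torsor over an open set of it. Both morphisms are therefore smooth.

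For (iii), apply the infinitesimal criterion. Suppose given a family $\zeta\subset C$ with map $\iota$ over an Artin ring, and a lifting $\zeta'$ of $\iota(\zeta)$ over a small extension. The local equation of $C$ lifts to an element of the ideal of $\zeta'$. Local liftings of a reduced curve extend to global liftings. We obtain a lifting $C'$ containing $\zeta'$. Since $H^1(\omega_C^b\otimes I_\zeta)=0$, the three sections lift to $C'$ with prescribed restrictions to $\zeta'$.
\end{proof}

\subsection{Dimension Bounds}
The following count is standard; see [Ba].

\begin{lm}\label{dim}
Fix a cycle of degree $n$ in $\C^2$ with $k$ distinct points. The modules with this support cycle form a subset of $\Com$ of dimension $n^2-k$. The noncyclic ones form a subset of dimension at most $n^2-k-2$.
\end{lm}

\begin{proof}
Consider first commuting nilpotent pairs of size $m$. Let $A$ have $\ell$ Jordan blocks. Modulo its radical, the centralizer of $A$ is a product of matrix algebras whose sizes add up to $\ell$. The nilpotent elements of the centralizer thus form an irreducible subset of codimension $\ell$. So the pairs with $A$ in a given conjugacy class form an irreducible set of dimension $m^2-\ell$.

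If $\ell=1$, all these pairs are cyclic. If $\ell=2$, a monomial ideal provides a cyclic pair, so the general pair is cyclic. Hence the nilpotent pairs have dimension $m^2-1$, and the noncyclic ones have dimension at most $m^2-3$.

For a cycle with multiplicities $m_1,\dots,m_k$, the decomposition of $\C^n$ by supports contributes a further $n^2-\sum m_i^2$ parameters.
\end{proof}

Letting the points move on a curve $f=0$, we obtain three bounds for the modules supported set-theoretically on the curve:
\begin{equation}\label{bounds}
\begin{array}{ll}
\text{all such modules:}&\dim\leq n^2,\\
\text{those whose support meets a given finite set:}&\dim\leq n^2-1,\\
\text{the noncyclic ones:}&\dim\leq n^2-2.
\end{array}
\end{equation}

\section{The Koszul Homology of the Commutator}\label{kos}

\subsection{Ginzburg's Theorems}
The diagonalizable pairs are dense in $\Com$, which has dimension $n^2+n$. The isospectral commuting variety is the reduced variety of commuting pairs with an ordering
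$$z_i=(x_i,y_i),\qquad1\leq i\leq n,$$
of their joint eigenvalues. Let $X$ be its normalization. Let $\R$ be the direct image of $\oh_X$ under the finite map $X\to\g\times\g$.

Let $Y$ be the nonsingular variety of triples $(\bo,A,B)$, where $\bo\subset\g$ is a Borel subalgebra containing $A$ and $B$. Let $p:Y\to\g\times\g$ be the projection. On $Y$ there are vector bundles $\nil\subset\bo$, where $\nil$ is the nilradical. The quotient $\h=\bo/\nil$ is trivial. The diagonal entries give a basis $e_1,\dots,e_n$ of $\h^*$ and functions $x_i,y_i$ on $Y$. The commutator is a section of $\nil$. Let $K_\nil=\bigwedge^\bullet\nil^*$ be its Koszul complex.

Two results of [Gi, Theorems 1.3.4 and 1.6.1] are needed.
\begin{enumerate}
\item[(G1)] $X$ is Cohen--Macaulay.
\item[(G2)] $Rp_*K_\nil$ has cohomology only in degree $0$. This cohomology is the algebra $\R$, compatibly with the functions $x_i,y_i$.
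\end{enumerate}
The identification respects conjugation by $G$ and the scaling of $(A,B)$.

\subsection{Step I}
Let $K=(\bigwedge^\bullet\g^*\otimes\oh,\partial)$ be the Koszul complex of $[A,B]$ on $\g\times\g$. Let $H_i$ be its homology sheaves. Thus $H_0=\oh_\Com$.

Let $K_\bo=\bigwedge^\bullet\bo^*$ be the Koszul complex on $Y$ of the commutator viewed as a section of $\bo$. The $e_i\in\h^*\subset\bo^*$ are cycles. Filter $K_\bo$ by the powers of the ideal they generate. The graded pieces are $\bigwedge^i\h^*\otimes K_\nil[i]$. By (G2), multiplication identifies the homology of $Rp_*K_\bo$ with $\R\otimes\bigwedge^\bullet\h^*$. Restriction of linear forms from $\g$ to $\bo$ defines $\rho:K\to Rp_*K_\bo$, and hence an algebra map
$$\rho:H_\bullet\to\R\otimes\textstyle\bigwedge^\bullet\h^*.$$

\begin{pr}\label{split}
The map $\rho$ has an $\oh$-linear left inverse which commutes with multiplication by every $1$-cycle of $K$.
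\end{pr}

\begin{proof}
The left inverse is obtained by duality. Let $N=\operatorname{rank}\nil$, so $n^2=2N+n$. Give the entries of $A$ and $B$ degree $1$ and the Koszul generators degree $2$. The wedge product gives
$$K^\vee\cong K\otimes\det\g\,[-n^2],\qquad K_\bo^\vee\cong K_\bo\otimes\det\bo\,[-N-n].$$
The two determinants have degrees $-2n^2$ and $-2(N+n)$.

The variety $Y$ is the bundle $\bo\oplus\bo$ over the flag variety, whose canonical bundle is $\det\nil$. The relative dualizing complex of $p$ is therefore
$$p^!\oh=\det\nil\otimes(\det\bo)^{-2}\,[-N],$$
in degree $-2N$. As $G$-bundles, $\det\nil\cong\det\bo$. Hence $K_\bo^\vee\otimes p^!\oh$ is $K_\bo[-n^2]$, with degrees shifted by $-2n^2$. These are exactly the shifts relating $K^\vee$ to $K$. By Grothendieck duality for the projective morphism $p$, the dual of $\rho$ is a $G$-equivariant map of degree $0$,
$$\tau:Rp_*K_\bo\to K.$$
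Multiplication by a $1$-cycle of $K$ commutes with $\rho$ and is self-dual for both wedge pairings. So it commutes with $\tau$.

We claim $\tau(1)\in H_0$ is a nonzero constant. Let $\Com^\circ$ be the nonsingular open set of pairs with distinct joint eigenvalues. Over $\Com^\circ$, the variety $X$ is the \'etale cover
$$G/D\times\{(z_1,\dots,z_n)\text{ distinct}\}$$
of degree $n!$, where $D$ is the diagonal torus. There, $\tau:\R\to H_0$ has the form $a\mapsto\mathrm{Tr}(ua)$ for a regular function $u$ on the cover. The function $u$ is $G$-invariant and of degree $0$. The diagonals have codimension $2$ in $(\C^2)^n$, so $u$ is a polynomial in the $z_i$. Hence $u$ is constant.

To see $u\neq0$, work \'etale locally on the open set of $\g\times\g$ where $A$ is regular semisimple. There $Y$ has $n!$ sheets, one for each Borel subalgebra $\bo$ containing $A$. Each sheet embeds as the subscheme $B\in\bo$. Since $\mathrm{ad}\,A$ is invertible on $\g/\bo$, the components of $[A,B]$ in $\g/\bo$ form a regular sequence defining the sheet. So $K\to K_\bo$ is a quasi-isomorphism for each sheet. It follows that $\rho$ is locally a split injection there, and $\tau$ is locally a split surjection. Thus $u\neq0$.

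The element $\tau(1)$ has degree $0$, so it is a constant in the graded ring $\oh(\Com)$. Its value is $n!\,u$. The claim is proven. Rescale $\tau$ so that $\tau(1)=1$.

Finally, $\rho$ and the wedge pairings are maps of differential graded $K$-modules. Duality is functorial, so the same is true of $\tau$ in the derived category of such modules. The composition $\tau\rho$ is then an $H_\bullet$-linear endomorphism of $H_\bullet$ fixing $1$. It is the identity.
\end{proof}

\begin{co}\label{red}
The scheme $\Com$ is reduced, normal, and Cohen--Macaulay.
\end{co}

\begin{proof}
The ring $\oh_\Com$ is a subring and a direct summand of its finite extension $\R$. The latter is a normal domain, and is Cohen--Macaulay by (G1).
\end{proof}

Let $\Com^c\subset\Com$ be the open set of cyclic modules. It is smooth over $\Hilb$, hence nonsingular. Let $V$ also denote the pullback of the tautological bundle. On $\Com^c$, the sheaf $H_1$ is the kernel of the map from $\g^*$ to the conormal bundle. Under the trace form, this kernel is the centralizer $\C[A,B]=V$ of the pair. Therefore
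\begin{equation}\label{cyc}
H_i=\textstyle\bigwedge^iV,\qquad\omega_{\Com}=\det V\qquad\text{on }\Com^c.
\end{equation}

\section{The Local Problem}\label{loc}

\subsection{The Local Result}
The second equation is now imposed.

\begin{pr}\label{local}
There is a coherent sheaf $\N$ on $Z$ with the following properties.
\begin{enumerate}
\item[(i.)] $\N$ is flat over $P$. Each $\N_f$ is Cohen--Macaulay of pure dimension $n^2$.
\item[(ii.)] The support of $\N$ is all of $Z$.
\item[(iii.)] On the locus of cyclic modules, $\N\cong\det V$.
\end{enumerate}
\end{pr}

\subsection{Step II}
Pull back $K$, $H_i$, and $\R$ to $\g\times\g\times P$. For arbitrary matrices, define $f(A,B)$ by symmetrizing each monomial. Then $f(A,B)$ is a linear combination of powers $(aA+bB)^k$. Each of these satisfies
$$\tr\big([A,B](aA+bB)^k\big)=0.$$
Hence the linear form $\xi=\tr(f(A,B)\,\cdot\,)$ is a $1$-cycle of $K$. Define
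$$\N=H_n/\xi H_{n-1}.$$

\begin{proof}[Proof of Proposition \ref{local}]
If $A,B\in\bo$, the diagonal entries of $f(A,B)$ are the $f(z_i)$. So
$$\rho(\xi)=\sum_if(z_i)\,e_i.$$
By Proposition \ref{split}, $H_i=0$ for $i>n$, and the complex
\begin{equation}\label{res}
0\to H_0\xrightarrow{\ \xi\ }H_1\xrightarrow{\ \xi\ }\cdots\xrightarrow{\ \xi\ }H_n
\end{equation}
is a direct summand of the Koszul complex of $f(z_1),\dots,f(z_n)$ on $\R$.

Fix $f\in P$. By (\ref{bounds}), these $n$ functions cut out a subset of $X$ of dimension at most $n^2=\dim X-n$. By (G1), they form a regular sequence. Since this holds for every $f$, they form a regular sequence on $X\times P$. The quotient is flat over $P$, with Cohen--Macaulay fibers of pure dimension $n^2$. Thus (\ref{res}) is a resolution of $\N$, and $\N$ is a direct summand of this quotient. Part (i) is proven.

To find the support, consider the operator
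$$\delta=\partial+\xi\wedge$$
on $K$. Since $\xi$ is a cycle, $\delta^2=0$. So $(K,\delta)$ is a $2$-periodic complex of free modules. Filter it by the subcomplexes
$$\ker(\partial|_{K_i})\oplus K_{i+1}\oplus K_{i+2}\oplus\cdots.$$
The graded pieces have homology $H_i$. The first page of the spectral sequence is (\ref{res}). Hence the homology of $(K,\delta)$ is $\N$.

Let $v\in\g$ and $\alpha\in\g^*$. The anticommutator of $\delta$ with contraction by $v$ is $\xi(v)$. The anticommutator of $\delta$ with $\alpha\wedge$ is $\alpha([A,B])$. So every equation of $Z$ is null-homotopic on $(K,\delta)$, and $\N$ is an $\oh_Z$-module.

Suppose the stalk of $\N$ vanished at a point of $Z$. Then $(K,\delta)$ would be an exact periodic complex of free modules over a regular local ring. Its kernels would be syzygies of arbitrarily high order, hence free. The complex would split, and would remain exact over the residue field. But $\delta$ vanishes at every point of $Z$. This contradiction proves (ii).

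On the cyclic locus, (\ref{cyc}) identifies $\xi$ with the section $f$ of $V$, whose zero scheme is $Z$. Hence $\N=\det V\otimes\oh_Z$ there.
\end{proof}

\section{The Universal Moduli Space}\label{glob}

\subsection{Proof of Theorem \ref{two}}
Let $Q$ be a chart as in Lemma \ref{chart}. Let $\N_Q$ be the pullback of $\N$. By Proposition \ref{local}, $\N_Q$ is flat over $S$, and its fibers are Cohen--Macaulay with full support. It suffices to identify $\N_Q$ with the pullback of $\vartheta$.

Let $Q^1\subset Q$ be the open set where $M$ is cyclic and is supported at nonsingular points of the curve. Let $Q^0\supset Q^1$ be the open set where $E$ is locally free. By Proposition \ref{local}, each $Z_f$ has pure dimension $n^2$. The bounds (\ref{bounds}) now show:
\begin{enumerate}
\item[(a)] $Q^1$ is dense in every fiber of $Q\to S$.
\item[(b)] The complement of $Q^1$ has codimension at least $2$ in $Q$.
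\end{enumerate}
For (b), recall that the singular curves have codimension at least $1$ in $S$.

Over $Q^1$, the module $M$ is locally isomorphic to $\oh_\zeta$ for a relative Cartier divisor $\zeta$. So $\det E=W^r(-\zeta)$. Since $W$ is trivial near $\zeta$,
\begin{equation}\label{theta}
\lambda(\det E)^{-1}\cong\det V\otimes\lambda(W^r)^{-1}\qquad\text{on }Q^1.
\end{equation}
The last factor comes from $S$ and may be assumed trivial. Thus $\N_Q$ and $\vartheta$ agree on $Q^1$.

Both sheaves are direct images of their restrictions to $Q^1$. For $\N_Q$, this follows from (b), because $\N_Q$ is Cohen--Macaulay with full support. For $\vartheta$, it follows from (b) and the definition, because $Q^0$ is nonsingular. The Theorem is proven. \qed

\subsection{Proof of Theorem \ref{one}}
By (a), the vector bundles are dense in every fiber of $\T\to\B$. The stack $\T^0$ is smooth over $\B$. So the bundles on nonsingular curves are dense in $\T$. They form an irreducible stack. Semistability is open, and the semistable part of $\T$ surjects onto $\U$. The assertions on density and irreducibility follow.

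It remains to find the dimension of the fibers. Let $S\to\B$ be a connected smooth chart over which $\mathcal C$ has a section $\sigma$ through nonsingular points. Such charts cover $\B$. Scalar automorphisms of $E$ act trivially on
$$\vartheta\otimes(\sigma^*\det E)^{e+1-g}.$$
Let $\mathcal G$ be the invariant direct image of this sheaf on the good quotient $\U_S$. Invariants under a reductive group form a direct summand, compatibly with base change. By Theorem \ref{two}, the coherent sheaf $\mathcal G$ is flat over $S$, and its formation commutes with passage to fibers.

Over a nonsingular curve, $\mathcal G$ is the line bundle $\det^*\theta$, where $\theta$ is a principal theta bundle on $\mathrm{Pic}^e(C)$. By density, $\mathcal G$ is supported on all of $\U_S$. Every component of $\U_S$ has dimension $\dim S+r^2(g-1)+1$. The dimension formula for a flat module shows that every fiber has pure dimension $r^2(g-1)+1$. \qed

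\medskip
The flatness of $\mathcal G$ has a further consequence.

\begin{co}\label{verl}
Let $\Theta$ be an $\eta$-ample line bundle on $\U_S$. For every planar curve $C$ in $S$ and every nonsingular curve $C'$ in $S$,
$$\chi(\U_C,\mathcal G_C\otimes\Theta^k)=\chi(\U_{C'},\textstyle\det^*\theta\otimes\Theta^k).$$
For $k\gg0$, the sheaf $\eta_*(\mathcal G\otimes\Theta^k)$ is a vector bundle on $S$ with fibers $H^0(\U_C,\mathcal G_C\otimes\Theta^k)$.
\end{co}

\section{The Gorenstein Model}\label{gor}

\subsection{Haiman's Theorems}
Let $X_n$ be the reduced fiber product of $\Hilb$ and $(\C^2)^n$ over $\mathrm{Sym}^n\C^2$. Let $\mathcal P$ be the direct image of $\oh_{X_n}$ on $\Hilb$. The following facts are proven in [H1], [H2], and [BKR].
\begin{enumerate}
\item[(H1)] $X_n$ is normal, and $\mathcal P$ is a vector bundle.
\item[(H2)] The functor $R\Gamma(\mathcal P\otimes-)$ is an equivalence from the derived category of $\Hilb$ to the $S_n$-equivariant derived category of $(\C^2)^n$.
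\end{enumerate}
The inverse equivalence is the left adjoint
$$F\mapsto(\mathcal P^*\otimes^L_{\C[x_i,y_i]}F)^{S_n}.$$

\subsection{Step III}
Let $\Gamma$ be the normalization of the closure in $\Hilb\times\Com$ of the graph of $\Com^c\to\Hilb$.

\begin{pr}\label{gamma}
The complement of $\Com^c$ in $\Gamma$ has codimension at least $2$. The variety $\Gamma$ is Gorenstein, with $\omega_\Gamma\cong\det V$.
\end{pr}

\begin{proof}
The fiber of $\Hilb$ over a cycle with $k$ distinct points has dimension $n-k$. By Lemma \ref{dim}, each stratum of $\Hilb\times_{\mathrm{Sym}^n\C^2}\Com$ has dimension
$$2k+(n-k)+(n^2-k)=n^2+n.$$
The part over the noncyclic modules has dimension at most $n^2+n-2$. The first assertion follows.

By (H1) and (G1), $\mathcal P^*\boxtimes\R$ is Cohen--Macaulay of dimension $n^2+3n$. Each factor carries an action of the $x_i$ and $y_i$. Divide by the $2n$ differences of the two actions. The quotient is supported on the fiber product above. So the differences form a regular sequence, and the quotient is Cohen--Macaulay of pure dimension $n^2+n$. The same holds for its direct summand
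$$\mathcal K=(\mathcal P^*\otimes_{\C[x_i,y_i]}\R)^{S_n}.$$

By (H1), the restriction of $\R$ to $\Com^c$ is the pullback of $\mathcal P$. Over $\Com^c$, the pairing of $\mathcal P^*$ with $\mathcal P$ gives a surjection from $\mathcal K$ to the structure sheaf of the graph. By (H2), applied to the structure sheaf of a point $I\in\Hilb$, it is an isomorphism on each slice $\Hilb\times\{M\}$. The graph is flat over $\Com^c$. So the surjection is an isomorphism by Nakayama's Lemma.

The rest of the support of $\mathcal K$ has dimension at most $n^2+n-2$. Hence $\mathcal K$ is the direct image of the structure sheaf of the graph. By normality, so is $\oh_\Gamma$. Therefore $\Gamma$ is Cohen--Macaulay. By (\ref{cyc}), the reflexive sheaves $\omega_\Gamma$ and $\det V$ agree outside codimension $2$. They are isomorphic.
\end{proof}

\subsection{Proof of Theorem \ref{three}}
Take a chart as in Lemma \ref{chart}. Work over a small neighborhood of the image of $q$ in $Z_S$, and let
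$$\widetilde Z=\Gamma\times_{\Hilb}\Hilb_S.$$
The condition $IM=0$ is closed, so it holds on $\Gamma$. Hence $\widetilde Z$ maps to $Z_S$. The map is projective, with $\det V$ relatively ample. It is an isomorphism over the cyclic modules.

By Lemma \ref{chart}(iii), $\widetilde Z$ is smooth over $\Gamma$. By Proposition \ref{gamma}, $\widetilde Z$ is normal and Gorenstein, and its noncyclic locus has codimension at least $2$. The scheme $\Hilb_S$ is the zero scheme of a regular section of $V$ on $\Hilb\times S$. Adjunction gives, locally on $S$,
\begin{equation}\label{can}
\omega_{\widetilde Z}\cong(\det V)^2.
\end{equation}

Let $\widetilde Q=Q\times_{Z_S}\widetilde Z$. By the above and (b) of section \ref{glob}, the complement of $Q^1$ has codimension at least $2$ in both $Q$ and $\widetilde Q$. By (\ref{theta}) and normality, the direct image of $(\det V)^k$ on $Q$ is the pullback of $j_*\lambda(\det E)^{-k}$. The schemes $\widetilde Q$ are therefore charts of
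$$\widetilde\T=\mathrm{Proj}_{\T}\bigoplus_{k\geq0}j_*\lambda(\det E)^{-k}.$$
Parts (i) and (ii) follow.

Let $\zeta$ be the universal subscheme over $\widetilde Q$. Then $W^r\otimes I_\zeta$ is a flat family of rank $1$ torsion free sheaves. It equals $\det E$ over $Q^1$. As the base is Cohen--Macaulay, this sheaf is Cohen--Macaulay on the total space of the curve. So it is the direct image of its restriction over $Q^1$. These families are thus canonical, and they glue. Part (iii) is proven. \qed

\section{Singularities of High Multiplicity}\label{sing}

Let $p\in C$ be a singular point of multiplicity $m$. Suppose $E$ is isomorphic to $\mathfrak m_p^{\oplus a}\oplus\oh^{\oplus(r-a)}$ at $p$ and is locally free elsewhere. In Lemma \ref{chart}, the injection can be chosen so that $M_p=\C_p^{\oplus a}$ and the rest of $M$ is supported at nonsingular points. The latter part contributes a factor smooth over $S$. So the local model of $\T$ at $(C,E)$ is $Z_S$, with $n=a$, at the point $A=B=0$.

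\subsection{Failure of Rational Singularities}
Over nodal curves, $\T$ has rational singularities ([F], [Su]). This does not persist.

\begin{pr}
If $a=22$ and $m\geq22$, the normalization of $\T$ does not have rational singularities over $(C,E)$.
\end{pr}

\begin{proof}
Let $n=22$, and suppose the singularities are rational. Then top degree forms on the nonsingular locus extend to a resolution. By (\ref{can}), such forms generate $\omega_{\widetilde Z}$. So $\widetilde Z$ has canonical singularities over the given point. Since $m\geq n$, every ideal of colength $n$ supported at $p$ contains $f$. Hence $\Gamma$ has canonical singularities along its entire fiber over $0\in\Com$. It follows that every top degree form on $\Com^c$ is square integrable near $0$. We exhibit a form which is not.

Let $dg$ be an invariant top degree form on $G/D$. Let $\Delta$ be an alternating polynomial in the $z_i$, and let $v$ be the Vandermonde determinant of the $x_i$. Consider
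$$\Omega=\Delta\,dx_1\cdots dx_n\,dy_1\cdots dy_n\,dg.$$
Where $A$ is a cyclic matrix, write $B=\sum_{k<n}c_kA^k$. Up to constants, $dA=v^2\,dx\,dg$ and $dy=v\,dc$. Thus $\Omega=(\Delta/v)\,dA\,dc$. The quotient $\Delta/v$ is a polynomial in the $c_k$ and the symmetric functions of the $x_i$. So $\Omega$ is regular where $A$ is cyclic, and likewise where $B$ is cyclic. The remaining locus has codimension at least $2$. Hence $\Omega$ is regular on $\Com^c$.

Take for $\Delta$ the alternant of the $21$ monomials of degree at most $5$ and one monomial of degree $6$. Its degree is $76$. For small $\epsilon$, consider the pairs $g\,\mathrm{diag}(z)\,g^{-1}$ with
$$|z|\leq\epsilon,\qquad\|g\|\,\|g^{-1}\|\leq1/\epsilon.$$
They lie in a bounded set independent of $\epsilon$.

In the Cartan decomposition of $PGL_n(\C)$, Haar measure has density $\prod_{i<j}\sinh^2(h_i-h_j)$. Place half of the $h_i$ near $0$ and half near $\log(1/\epsilon)$. We see that the allowed $g$ have volume at least a constant times $\epsilon^{-n^2/2}$. Each coset of the diagonal torus meets this set in volume $O(|\log\epsilon|^{n-1})$. The integral of $|\Omega|^2$ over these pairs is therefore at least a constant times
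$$\epsilon^{\,2\cdot76+4n-n^2/2}\,|\log\epsilon|^{1-n}=\epsilon^{-2}\,|\log\epsilon|^{-21}.$$
This is unbounded as $\epsilon\to0$. Since $\Omega$ is homogeneous, it is not square integrable on any neighborhood of $0$.
\end{proof}

\subsection{Reducedness to Finite Order}
The equations $f(A,B)=0$ vanish to order $m$ at the origin. So reducedness of all fibers of $\T\to\B$, for all $g$ and $r$, would imply reducedness of $\Com$. Corollary \ref{red} establishes this limiting case. It yields the following partial result on the fibers.

\begin{pr}
On a smooth chart of the fiber $\T_C$, every nilpotent function vanishes to order at least $m$ at the points over $E$.
\end{pr}

\begin{proof}
The assertion is unchanged by smooth morphisms. It suffices to prove it for $Z_f$ at the origin. Let $\phi\in\widehat\oh_{\Com,0}$ have nilpotent image on $Z_f$. For each $g\in G$, the power series
$$\phi\big(g\,\mathrm{diag}(z)\,g^{-1}\big)$$
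is nilpotent modulo $f(z_1),\dots,f(z_n)$. These equations define a product of reduced curves. So the series lies in the ideal they generate, and has order at least $m$.

The homogeneous parts of $\phi$ of degree less than $m$ therefore vanish on all diagonalizable pairs. By Corollary \ref{red}, they are zero.
\end{proof}

\end{document}
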